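\documentclass[11pt,oneside,a4paper,reqno]{amsart}
\usepackage[a4paper,width=160mm,top=25mm,bottom=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}

\title[Infinite trees in the arboreal gas]{Infinite Trees and a Gap at 1 for the Arboreal Gas on Transient Vertex-Transitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The arboreal gas is Bernoulli bond percolation conditioned to contain no cycle. We prove that it percolates on every uniformly transient network: if the effective conductance from each vertex to infinity is at least $\varepsilon$, then any parameter $\beta>5/\varepsilon$ suffices. Consequently, the arboreal gas on a vertex-transitive graph has a percolation phase if and only if the graph is transient, and its threshold is then within universal constant factors of the inverse degree.

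Furthermore, in isoperimetric dimension greater than four, wired limits at large $\beta$ contain infinitely many infinite trees. This confirms, in that regime, a conjecture stated by Halberstam and Hutchcroft for $\ZZ^d$. The same method shows that the vertex-reinforced jump process and the edge-reinforced random walk are transient at weak reinforcement on every uniformly transient network.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix an infinite graph $G=(V,E)$, connected and locally finite, with positive conductances $(c(e))_{e\in E}$. For a finite set $\Lambda\subset V$, let $G_\Lambda$ be the graph obtained by identifying $V\setminus\Lambda$ to a single vertex $\partial$. The \textit{arboreal gas} with parameter $\beta>0$ is the probability measure
\[
\PP_{\Lambda,\beta}(F)\propto\prod_{e\in F}\beta c(e)
\]
on the \textit{forests} of $G_\Lambda$, that is, its acyclic sets of edges. Equivalently, it is bond percolation with parameters $\beta c(e)/(1+\beta c(e))$, conditioned to contain no cycle. A \textit{wired limit} is a weak limit of these measures on $\{0,1\}^E$ along some exhaustion of $V$. We want to know when
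\[
\theta_v(\beta):=\inf_{\Lambda\ni v}\PP_{\Lambda,\beta}(v\lr\partial)
\]
is positive.

Write $\mathcal C$ for effective conductance and $g_\Lambda$ for the Green function of $G_\Lambda$, normalised so that $g_\Lambda(v,v)$ is the effective resistance between $v$ and $\partial$. The network is \textit{uniformly transient} if, for some $\varepsilon>0$,
\begin{equation}\label{eq:UT}
\mathcal C(v\lr\infty)\geq\varepsilon\qquad\text{for all }v\in V.
\end{equation}
Easo, Severo and Tassion \cite{EST} showed that uniform transience bounds the number of minimal edge cutsets, and hence gives a percolation phase for the unconditioned model. Bassil \cite{Bas} obtained the analogue for vertex cutsets and site percolation. Our main theorem says that the percolation phase survives the conditioning.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:UT}, let $\beta>5/\varepsilon$, and put $\alpha:=1-5/(\varepsilon\beta)$. For every finite $\Lambda\subset V$ and every $v\in\Lambda$,
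\begin{equation}\label{eq:theta}
\PP_{\Lambda,\beta}(v\lr\partial)\geq\sqrt\alpha,
\end{equation}
and for every $f:\Lambda\to[0,\infty)$,
\begin{equation}\label{eq:twopoint}
\frac{\alpha}{\beta}\,\langle f,g_\Lambda f\rangle
\leq\sum_{x,y\in\Lambda}f(x)f(y)\,\PP_{\Lambda,\beta}(x\lr y\nlr\partial)
\leq\frac1{\alpha\beta}\,\langle f,g_\Lambda f\rangle .
\end{equation}
Moreover, every wired limit almost surely contains an infinite tree.
\end{theorem}

As far as we know, percolation of the arboreal gas had been proved only on particular graphs. These include complete graphs \cite{LuP}, wired regular trees \cite{Eas,RX} and, most importantly, $\ZZ^d$ with $d\geq3$. The last case is a theorem of Bauerschmidt, Crawford and Helmuth \cite{BCH}. Their renormalisation group analysis treats sufficiently large $\beta$, and on $\ZZ^d$ it also gives pointwise asymptotics finer than \eqref{eq:twopoint}.

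Theorem~\ref{thm:main} needs no symmetry, and its threshold is explicit. With unit conductances, the resistance from a vertex to infinity is $0.2527\ldots$ on $\ZZ^3$ and $0.1549\ldots$ on $\ZZ^4$. So $\beta\geq1.27$ suffices on $\ZZ^3$, and the \textit{uniform} forest ($\beta=1$) percolates on $\ZZ^d$ for every $d\geq4$.

For unconditioned bond percolation, transience is much more than is needed: isoperimetric dimension greater than $1$ is enough (see \cite{HST} and the references there). In contrast, Bauerschmidt, Crawford, Helmuth and Swan \cite{BCHS} proved that the arboreal gas never percolates on $\ZZ^2$. Thus Theorem~\ref{thm:main} cannot follow from a count of cutsets alone. On vertex-transitive graphs, transience turns out to be the exact criterion.

\begin{corollary}[Gap at 1 for the arboreal gas]\label{cor:gap}
There is a universal constant $K_0$ with the following property. Let $G$ be vertex-transitive of degree $\Delta$, with unit conductances.
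\begin{enumerate}
\item If $G$ is recurrent, then $\theta_v(\beta)=0$ for every $\beta>0$.
\item If $G$ is transient, then $\theta_v(\beta)>0$ for every $\beta>K_0/\Delta$, while $\theta_v(\beta)=0$ for every $\beta<1/\Delta$.
\end{enumerate}
\end{corollary}

In terms of $p=\beta/(1+\beta)$, either there is no percolation for any $p<1$, or there is percolation for all $p>K_0/(K_0+1)$. The corresponding gap for Bernoulli percolation is due to Panagiotis and Severo \cite{PS} for Cayley graphs, and to \cite{EST,Bas,HST} for vertex-transitive graphs.

The next question is how many infinite trees there are. Halberstam and Hutchcroft \cite{HH} proved that translation-invariant Gibbs measures on $\ZZ^3$ and $\ZZ^4$ have at most one. They gave evidence for the conjecture that the supercritical phase has infinitely many when $d\geq5$. We prove this for wired limits at large $\beta$. For a finite set $A\subset V$, let $|\partial^EA|_c$ denote the total conductance of the edges leaving $A$.

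\begin{theorem}\label{thm:many}
Suppose that $\bar c:=\sup_x\sum_{y\sim x}c(x,y)$ is finite, and that there are $\kappa>0$ and $d>4$ such that
\begin{equation}\label{eq:iso}
|\partial^EA|_c\geq\kappa|A|^{(d-1)/d}\qquad\text{for all finite }A\subset V.
\end{equation}
Let $\varepsilon$ be as in \eqref{eq:UT} and let $\beta\geq100/\varepsilon$. Then every wired limit almost surely contains infinitely many infinite trees.
\end{theorem}

These hypotheses imply \eqref{eq:UT} for some $\varepsilon$; see \cite[Theorem~6.41]{LP} and \cite[Section~7]{Bas}. They hold on every vertex-transitive graph whose volume growth is not $O(r^4)$ \cite[Section~5]{Woe}, and for these graphs $\beta\geq20K_0/\Delta$ suffices. We make no claim about the rest of the supercritical phase.

Our method also applies to two reinforced walks. The \textit{vertex-reinforced jump process} (VRJP) with weights $W$ jumps from $x$ to $y$ at rate $W_{xy}(1+L_y)$, where $L_y$ is the time spent so far at $y$. The \textit{edge-reinforced random walk} (ERRW) with initial weights $a$ crosses an adjacent edge $e$ with probability proportional to $a_e$ plus the number of earlier crossings of $e$.

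\begin{theorem}\label{thm:reinforced}
Assume \eqref{eq:UT} and let $\beta>3/\varepsilon$. Then the VRJP with weights $\beta c(e)$ and the ERRW with initial weights $1+\beta c(e)$ almost surely return to their starting vertex only finitely many times.
\end{theorem}

Transience at weak reinforcement was known on $\ZZ^d$ for $d\geq3$ \cite{DSZ,ST,DST} and on non-amenable graphs of bounded degree \cite{ACK}. Both processes are recurrent on recurrent networks \cite{Pou}. Hence, on a vertex-transitive graph, each of them has a transient phase exactly when simple random walk is transient.

The proofs start from a known representation of these models by a random positive field $\psi$ \cite{BCHS,STZ}. For the arboreal gas, $\PP(v\lr\partial)=\EE[\psi_v]$. An integration by parts in one variable gives
\[
\EE[\psi_v^{-2}]=1+5\,\EE[\mathcal R_\psi(v\lr\partial)],
\]
where $\mathcal R_\psi$ is the effective resistance for the conductances $\beta c(x,y)\psi_x\psi_y$. By Thomson's principle, the last expectation is at most $(\varepsilon\beta)^{-1}\max_x\EE[\psi_x^{-2}]$, so the estimate closes on itself. The idea of combining such Ward identities with resistance bounds is due to Disertori, Spencer and Zirnbauer \cite{DSZ}, who use it within an induction on scales adapted to the lattice. The point here is that the moment of order $-2$ gives a \textit{linear} inequality, which removes the need for any induction or geometry.

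\section{Background, definitions and notation}\label{sec:background}

\subsection*{Finite networks}
A finite network is a connected graph on a finite set $U\cup\{\partial\}$ with positive edge weights $W_{xy}=W_{yx}$. We set $W_{xy}=0$ on non-edges, $\eta_x:=W_{x\partial}$, and $W_F:=\prod_{e\in F}W_e$ for a set of edges $F$. Loops are deleted, and parallel edges are merged by adding their weights. This does not affect connection probabilities, since a forest contains at most one edge from each parallel class. We write $Z:=\sum_FW_F$, the sum being over forests, and $\PP_W(F):=W_F/Z$. The main example is $G_\Lambda$, with $U=\Lambda$ and $W=\beta c$.

\subsection*{Green functions}
For a function $u$ vanishing at $\partial$, let $\mathcal E_W(u):=\sum_{\{x,y\}}W_{xy}(u_x-u_y)^2$. The Green function $g_W$ is the inverse of the $U\times U$ matrix of this quadratic form. The Dirichlet and Thomson principles \cite[Chapter~2]{LP} state that
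\begin{equation}\label{eq:variational}
\langle f,g_Wf\rangle=\max_u\big\{2\langle f,u\rangle-\mathcal E_W(u)\big\}=\min_I\sum_e\frac{I(e)^2}{W_e},
\end{equation}
where $I$ ranges over the flows with divergence $f$ on $U$. We put
\[
R^*:=\max_{x\in U}g_W(x,x).
\]
In the main example $g_W=g_\Lambda/\beta$, and \eqref{eq:UT} gives $R^*\leq1/(\varepsilon\beta)$.

\subsection*{Paths}
Paths are self-avoiding and may consist of a single vertex. We identify a path $\omega$ with its edge set in the expression $W_\omega$, and with its set of vertices in $U$ elsewhere.

\subsection*{Wiring}
For $S\subset U$, let $W^S$ be the network in which $S$ is identified with $\partial$, and let $Z^S$ be its partition function. Thus $Z^\varnothing=Z$ and $Z^U=1$. Wiring does not increase $R^*$. The forests of $W^S$ correspond to the forests of $W$ in which the vertices of $S\cup\{\partial\}$ lie in distinct trees. It follows that
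\begin{align}
\PP_W(S\cup\{\partial\}\text{ lie in distinct trees})&=Z^S/Z,\label{eq:distinct}\\
\PP_W(T\subset F)&=W_TZ^S/Z&&\text{for a tree $T$ on $S\cup\{\partial\}$},\label{eq:tree}\\
\PP_W(\omega\subset F,\ \omega\nlr\partial)&=W_\omega Z^\omega/Z&&\text{for a path $\omega$ in $U$}.\label{eq:path}
\end{align}

\section{Preliminaries}\label{sec:prelim}

Throughout this section and the next we work on a fixed finite network. The measure $\nu$ defined below was introduced by Sabot, Tarr\`es and Zeng \cite{STZ}; for the version with a boundary and for its marginals, see \cite{SZ,LW}. Its relation to forests is, in other coordinates, the representation of \cite{BCHS}, which builds on \cite{CJSSS}. We include elementary proofs of the facts that we need.

For $b\in\mathbb R^U$, let $H$ be the $U\times U$ matrix with $H_{xx}=b_x$ and $H_{xy}=-W_{xy}$ for $x\neq y$. Let $\mathcal D$ be the set of $b$ for which $H$ is positive definite. On $\mathcal D$, define
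\[
\Gamma:=H^{-1},\qquad\psi:=\Gamma\eta,\qquad\psi_\partial:=1.
\]
For $S\subset U$, let $D_S$ and $\Gamma^S$ be the determinant and the inverse of the restriction of $H$ to $U\setminus S$. The Neumann series writes $\Gamma^S$ as a sum of positive terms over walks avoiding $S$. Hence $0\leq\Gamma^S\leq\Gamma$ entrywise, and $\psi>0$ by connectivity. The equation $H\psi=\eta$ reads
\begin{equation}\label{eq:bpsi}
b_x\psi_x=\sum_{y\in U\cup\{\partial\}}W_{xy}\psi_y\qquad(x\in U).
\end{equation}
Expanding the cofactor in Cramer's rule over permutations gives, for $x,y\in U\setminus S$,
\begin{equation}\label{eq:cramer}
D_S\,\Gamma^S_{xy}=\sum_{\omega:x\to y\text{ in }U\setminus S}W_\omega D_{S\cup\omega},
\qquad\text{and hence}\qquad
\psi_x\det H=\sum_{\omega:x\to\partial}W_\omega D_\omega .
\end{equation}

Let $g_\psi$ be the Green function for the weights $W_{xy}\psi_x\psi_y$. By \eqref{eq:bpsi}, every $u$ vanishing at $\partial$ satisfies
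\begin{equation}\label{eq:ground}
\langle\psi u,H\psi u\rangle=\sum_{\{x,y\}}W_{xy}\psi_x\psi_y(u_x-u_y)^2,
\qquad\text{so that}\qquad
g_\psi(x,y)=\frac{\Gamma_{xy}}{\psi_x\psi_y}.
\end{equation}
Finally, define a measure on $\mathcal D$ by
\[
\nu_W(db):=\exp\Big(-\tfrac12\langle1,H1\rangle-\tfrac12\langle\eta,\Gamma\eta\rangle+\langle\eta,1\rangle\Big)\frac{db}{\sqrt{(2\pi)^{|U|}\det H}} .
\]
We write $\nu[\,\cdot\,]$ for the integral against $\nu=\nu_W$.

Our calculations vary one coordinate $b_y$ at a time. Fix $y\in U$, let $w:=(W_{yx})_{x\in U\setminus\{y\}}$, and let $\Gamma':=\Gamma^{\{y\}}$, extended by zero to $U\times U$. Put
\[
h:=\Gamma'w+\mathbf 1_{\{y\}},\qquad\zeta:=\langle h,\eta\rangle,\qquad s:=b_y-\langle w,\Gamma'w\rangle .
\]
Only $s$ depends on $b_y$. We have $b\in\mathcal D$ if and only if $H$ is positive definite on $U\setminus\{y\}$ and $s>0$. Block inversion gives
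\begin{equation}\label{eq:block}
\det H=sD_{\{y\}},\qquad\Gamma_{xz}=\Gamma'_{xz}+\frac{h_xh_z}s,\qquad\psi_x=(\Gamma'\eta)_x+\frac{h_x\zeta}s .
\end{equation}
In particular $\zeta>0$, and
\begin{equation}\label{eq:aty}
\Gamma_{yy}=1/s,\qquad\psi_y=\zeta/s,\qquad g_\psi(y,y)=s/\zeta^2 .
\end{equation}

\begin{lemma}\label{lem:onesite}
The measure $\nu_W$ is a probability measure, and its marginal on $U\setminus S$ is $\nu_{W^S}$. Given $(b_x)_{x\neq y}$, the variable $s$ has density
\[
\rho(s):=(2\pi s)^{-1/2}e^{-(s-\zeta)^2/(2s)}\qquad(s>0).
\]
Its moments $m_j:=\int s^j\rho(s)\,ds$ satisfy $m_1=1+\zeta$, $m_{-1}=1/\zeta$ and $m_{-2}=m_1/\zeta^3$.
\end{lemma}

\begin{proof}
The substitution $s\mapsto\zeta^2/s$ gives $m_j=\zeta^{2j+1}m_{-1-j}$. Substituting $r=(s-\zeta)/\sqrt s$ in the standard Gaussian integral gives $(m_0+\zeta m_{-1})/2=1$. So $m_0=1$ and $m_{-1}=1/\zeta$. Integrating the derivative of $s\rho(s)$ gives $m_1=m_0+\zeta^2m_{-1}=1+\zeta$.

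Let $H'$ and $\eta'$ denote restrictions to $U\setminus\{y\}$. Using \eqref{eq:block} and $\zeta=\eta_y+\langle w,\Gamma'\eta'\rangle$, we find
\[
\langle1,H1\rangle+\langle\eta,\Gamma\eta\rangle-2\langle\eta,1\rangle
=\langle1,H'1\rangle+\langle\eta'+w,\Gamma'(\eta'+w)\rangle-2\langle\eta'+w,1\rangle+\frac{(s-\zeta)^2}s .
\]
The boundary weights of $W^{\{y\}}$ are $\eta'+w$. Therefore $\nu_W(db)=\nu_{W^{\{y\}}}(db')\,\rho(s)\,ds$, where $b'=(b_x)_{x\neq y}$. The remaining claims follow by induction.
\end{proof}

Call a function of $b$ a \textit{monomial of order $k$} if it is a product of at most $k$ factors, each of the form $\det H$, $\Gamma_{xz}$, $\psi_x$ or $\psi_x^{-1}$.

\begin{lemma}\label{lem:tfield}
Under $\nu$, the field $t:=\log\psi$, for which $t_\partial=0$, has density
\begin{equation}\label{eq:tdensity}
(2\pi)^{-|U|/2}\sqrt{\tau(W,t)}\,\exp\Big(-\sum_{\{x,y\}}W_{xy}\big(\cosh(t_x-t_y)-1\big)-\sum_{x\in U\cup\{\partial\}}t_x\Big),
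\end{equation}
where $\tau(W,t)$ is the total weight of spanning trees for the weights $W_{xy}e^{t_x+t_y}$. In particular, every monomial is integrable.
\end{lemma}

\begin{proof}
By \eqref{eq:bpsi} and \eqref{eq:ground}, the map $b\mapsto t$ is a bijection from $\mathcal D$ to $\mathbb R^U$. Since $\partial t_x/\partial b_y=-\Gamma_{xy}\psi_y/\psi_x$, we have $db=\det H\,dt$. The matrix-tree theorem and \eqref{eq:ground} give $\det H=\tau(W,t)e^{-2\sum_xt_x}$. The exponent in the definition of $\nu$ equals $-\frac12\langle1-\psi,H(1-\psi)\rangle$. Evaluating it by \eqref{eq:ground} with $u=\psi^{-1}-1$ yields \eqref{eq:tdensity}.

As the network is connected, this density decays doubly exponentially in $\max_x|t_x|$. By \eqref{eq:ground}, monomials grow at most exponentially in the same quantity.
\end{proof}

\begin{lemma}[Representation of the arboreal gas]\label{lem:rep}
We have $\nu[D_S]=Z^S$ for every $S\subset U$. Consequently,
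\[
\EE[\,\cdot\,]:=\frac1Z\,\nu[\,\cdot\,\det H]
\]
is the expectation of a probability measure, and for $x,y\in U$,
\[
\PP_W(x\lr\partial)=\EE[\psi_x],\qquad\PP_W(x\lr y\nlr\partial)=\EE[\Gamma_{xy}].
\]
\end{lemma}

\begin{proof}
We argue by induction on $|U|$, the case $U=\varnothing$ being trivial. For $S\neq\varnothing$, the first claim follows from Lemma~\ref{lem:onesite} and the induction hypothesis for $W^S$. For $S=\varnothing$, pick $y\in U$ and note that $\zeta D_{\{y\}}=\psi_y\det H$. Then, by \eqref{eq:cramer},
\[
\nu[\det H]=\nu[sD_{\{y\}}]=\nu[(1+\zeta)D_{\{y\}}]=Z^{\{y\}}+\sum_{\omega:y\to\partial}W_\omega Z^\omega .
\]
By \eqref{eq:distinct} and \eqref{eq:tree}, the two terms on the right are the total weights of the forests with $y\nlr\partial$ and with $y\lr\partial$. Their sum is $Z$. The last two identities follow by integrating \eqref{eq:cramer} and comparing with \eqref{eq:tree} and \eqref{eq:path}.
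\end{proof}

We shall also use the following two results, in Sections~\ref{sec:gap} and~\ref{sec:reinforced} respectively.

\begin{theorem}[{\cite[Corollary~1.3]{TT}}]\label{thm:TT}
There is a universal $c_0>0$ such that, on every transient, connected, locally finite vertex-transitive graph, simple random walk never returns to its starting vertex with probability at least $c_0$.
\end{theorem}

\begin{theorem}[{\cite[Theorems~1 and~2]{ST}}]\label{thm:ST}
On a finite network, the sequence of vertices visited by the VRJP started at $o$ has the law of the random walk with random conductances $W_{xy}e^{t_x+t_y}$, where $t$ has density \eqref{eq:tdensity} on $\{t\in\mathbb R^{U\cup\{\partial\}}:t_o=0\}$. The ERRW with initial weights $a$ has the law of the same sequence when the $W_e$ are independent $\mathrm{Gamma}(a_e,1)$ random variables.
\end{theorem}

\section{A self-improving bound on the random conductances}\label{sec:key}

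All of our results rest on the next proposition. We will take $\Phi=\det H$ for Theorem~\ref{thm:main} and $\Phi=1$ for Theorem~\ref{thm:reinforced}. Monomials of higher order are needed for Theorem~\ref{thm:many}.

\begin{proposition}\label{prop:key}
Let $\Phi$ be a monomial of order $k$, and suppose that $\lambda:=(2k+3)R^*<1$. Then, for every $y\in U\cup\{\partial\}$,
\begin{equation}\label{eq:moment}
\frac{1-2\lambda}{1-\lambda}\,\nu[\Phi]\leq\nu[\Phi\psi_y^{-2}]\leq\frac1{1-\lambda}\,\nu[\Phi],
\end{equation}
and for every $f:U\to\mathbb R$,
\begin{equation}\label{eq:green}
\nu\big[\Phi\,\langle f,g_\psi f\rangle\big]\leq\frac{\nu[\Phi]}{1-\lambda}\,\langle f,g_Wf\rangle .
\end{equation}
\end{proposition}

\begin{proof}
Fix $y\in U$ and condition on $(b_x)_{x\neq y}$, so that $\Phi$ becomes a rational function of $s$. By \eqref{eq:block}, each factor of $\Phi$ has the form $(A+B/s)^{\pm1}$ with $A,B\geq0$. Hence
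\begin{equation}\label{eq:logder}
|s\,\partial_s\Phi|\leq k\Phi .
\end{equation}
The density $\rho$ decays faster than any power at $0$ and at $\infty$, and
\[
\frac{\rho'(s)}{\rho(s)}=-\frac1{2s}-\frac12+\frac{\zeta^2}{2s^2}.
\]
Integrating the derivative of $2s^2\Phi\rho$ therefore gives
\[
\int_0^\infty(s^2-\zeta^2)\,\Phi\rho\,ds=\int_0^\infty s\,(3\Phi+2s\,\partial_s\Phi)\,\rho\,ds .
\]
Divide by $\zeta^2$, use \eqref{eq:aty}, and integrate over the other coordinates. All terms are integrable by Lemma~\ref{lem:tfield} and \eqref{eq:logder}, and we obtain
\begin{equation}\label{eq:ward}
\nu[\Phi\psi_y^{-2}]-\nu[\Phi]=\nu\big[(3\Phi+2s\,\partial_s\Phi)\,g_\psi(y,y)\big].
\end{equation}

Now let $M:=\max_{x\in U\cup\{\partial\}}\nu[\Phi\psi_x^{-2}]$, which is finite. Given $f$, let $I$ be the minimising flow in \eqref{eq:variational} for the deterministic weights $W$. We use it as a test flow for the random weights $W_{xz}\psi_x\psi_z$. Since $(\psi_x\psi_z)^{-1}\leq\frac12(\psi_x^{-2}+\psi_z^{-2})$,
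\begin{equation}\label{eq:thomson}
\nu\big[\Phi\,\langle f,g_\psi f\rangle\big]
\leq\sum_{\{x,z\}}\frac{I(x,z)^2}{W_{xz}}\,\nu\Big[\frac{\Phi}{\psi_x\psi_z}\Big]
\leq M\,\langle f,g_Wf\rangle .
\end{equation}
Taking $f=\mathbf 1_{\{y\}}$ and using \eqref{eq:logder} and \eqref{eq:ward}, we get
\[
\big|\nu[\Phi\psi_y^{-2}]-\nu[\Phi]\big|\leq(2k+3)R^*M=\lambda M .
\]
This also holds for $y=\partial$, where the left side vanishes. Maximising over $y$ gives $M\leq\nu[\Phi]/(1-\lambda)$. Substituting this bound into the last two displays proves \eqref{eq:green} and \eqref{eq:moment}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We work on an arbitrary finite network with $5R^*\leq1-\alpha$. This includes $G_\Lambda$ with $W=\beta c$.

Proposition~\ref{prop:key} with $\Phi=\det H$ and $k=1$ gives
\begin{equation}\label{eq:k1}
\EE[\psi_v^{-2}]\leq\alpha^{-1},\qquad\EE\big[\langle f,g_\psi f\rangle\big]\leq\alpha^{-1}\langle f,g_Wf\rangle .
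\end{equation}
By Lemma~\ref{lem:rep} and Jensen's inequality,
\[
\PP_W(v\lr\partial)=\EE[\psi_v]\geq\EE[\psi_v^{-2}]^{-1/2}\geq\sqrt\alpha,
\]
which is \eqref{eq:theta}.

By \eqref{eq:k1}, the upper bound in \eqref{eq:twopoint} follows once we show that, for all $x,y\in U$,
\begin{equation}\label{eq:remove}
\EE[\Gamma_{xy}]\leq\EE[\Gamma_{xy}/\psi_x]\leq\EE[\Gamma_{xy}/(\psi_x\psi_y)]=\EE[g_\psi(x,y)].
\end{equation}
Condition on all coordinates except $b_y$. Under $\EE$, the conditional density of $s$ is $s\rho(s)/(1+\zeta)$. So the conditional mean of $\psi_y=\zeta/s$ is $\zeta/(1+\zeta)\leq1$. By \eqref{eq:block}, the ratio $\Gamma_{xy}/\psi_y=h_x/\zeta$ is constant, and $\psi_x$ is a non-decreasing function of $\psi_y$. If $\varphi$ is either $1$ or $1/\psi_x$, then $\varphi$ and $\psi_y$ have non-positive conditional covariance, whence
\[
\EE[\Gamma_{xy}\,\varphi]=\EE\Big[\frac{\Gamma_{xy}}{\psi_y}\,\psi_y\,\varphi\Big]\leq\EE\Big[\frac{\Gamma_{xy}}{\psi_y}\,\varphi\Big].
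\]
The case $\varphi=1$, with $x$ and $y$ exchanged, is the first inequality in \eqref{eq:remove}. The case $\varphi=1/\psi_x$ is the second.

For the lower bound in \eqref{eq:twopoint} we use the fact, also exploited in \cite{HH}, that a tree of the arboreal gas is a weighted spanning tree of its own vertex set. Let $\mathcal A$ be the vertex set of the tree containing $\partial$. For a connected set $A\ni\partial$, let $g^A$ be the Green function of the network induced on $A$. By the matrix-tree theorem, $g^A(x,y)$ is a ratio of two total weights. The denominator counts spanning trees of $A$. The numerator counts spanning forests of $A$ with exactly two trees, one containing $x$ and $y$ and the other containing $\partial$. Hence, for $x,y\in A\setminus\{\partial\}$,
\[
\PP_W(\mathcal A=A)\,g^A(x,y)=\PP_W\big(x\lr y\nlr\partial,\text{ and the trees of $x$ and $\partial$ have union }A\big).
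\]
The events on the right are disjoint as $A$ varies, so
\begin{equation}\label{eq:cut}
\PP_W(x\lr y\nlr\partial)\geq\sum_{A\ni x,y}\PP_W(\mathcal A=A)\,g^A(x,y).
\end{equation}
This inequality holds on every finite network, whatever the value of $R^*$.

Let $f\geq0$ and $u:=\sqrt\alpha\,g_Wf\geq0$. By \eqref{eq:variational}, $\langle f\mathbf 1_A,g^Af\mathbf 1_A\rangle\geq2\langle f\mathbf 1_A,u\rangle-\mathcal E_W(u)$. Averaging over $A$ and using \eqref{eq:theta} and \eqref{eq:cut}, we get
\[
\sum_{x,y}f(x)f(y)\,\PP_W(x\lr y\nlr\partial)\geq2\sqrt\alpha\,\langle f,u\rangle-\mathcal E_W(u)=\alpha\,\langle f,g_Wf\rangle .
\]
This completes the proof of \eqref{eq:twopoint}.

Finally, let $\PP$ be a wired limit. We claim that, for distinct vertices $x_1,\dots,x_j$,
\begin{equation}\label{eq:finite}
\PP(x_1,\dots,x_j\text{ lie in distinct finite trees})\leq(1-\sqrt\alpha)^j .
\end{equation}
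By monotone convergence, it suffices to treat the event that the trees are distinct and contained in a given finite set. This event depends on finitely many edges. For large $\Lambda$, it implies that $x_1,\dots,x_j,\partial$ lie in distinct trees. With $S_i:=\{x_1,\dots,x_i\}$, the probability of the latter event is
\[
\frac{Z^{S_j}}Z=\prod_{i=1}^j\frac{Z^{S_i}}{Z^{S_{i-1}}}=\prod_{i=1}^j\PP_{W^{S_{i-1}}}(x_i\nlr\partial),
\]
by \eqref{eq:distinct}. Wiring does not increase $R^*$, so each factor is at most $1-\sqrt\alpha$. This proves \eqref{eq:finite}.

Let $\mathcal F$ be the event that all trees are finite. For fixed $x$, we have $\PP(\mathcal F,\,x\lr y)\to0$ as $y\to\infty$. Given $j$ and $\delta>0$, we can therefore choose $x_1,\dots,x_j$ so that this probability is at most $\delta$ for each pair. Then $\PP(\mathcal F)\leq j^2\delta+(1-\sqrt\alpha)^j$. Letting $\delta\to0$ and then $j\to\infty$ gives $\PP(\mathcal F)=0$. \qed

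\begin{remark}
The vertex $\partial$ can be any vertex of a finite graph. On the tori $(\ZZ/L\ZZ)^d$ with $d\geq3$, effective resistances are bounded uniformly in $L$. So \eqref{eq:theta} gives a macroscopic tree at all large $\beta$, as first proved in \cite{BCH}. For $d=2$ the same conclusion holds once $\beta$ is a large multiple of $\log L$.
\end{remark}

\section{Proof of Corollary~\ref{cor:gap} - The Gap at 1}\label{sec:gap}

Take $x=y=v$ in \eqref{eq:cut}. By Rayleigh monotonicity, $g^A(v,v)\geq g_\Lambda(v,v)/\beta$. Rearranging gives, on any network,
\[
\PP_{\Lambda,\beta}(v\lr\partial)\leq\frac{\beta}{\beta+g_\Lambda(v,v)} .
\]
If $G$ is recurrent, the right side tends to zero along every exhaustion. This proves the first statement.

If $G$ is transient, then $\mathcal C(v\lr\infty)$ is $\Delta$ times the escape probability of simple random walk. By Theorem~\ref{thm:TT}, condition \eqref{eq:UT} holds with $\varepsilon=c_0\Delta$. Theorem~\ref{thm:main} then gives $\theta_v(\beta)>0$ for $\beta>K_0/\Delta$, where $K_0:=5/c_0$.

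In the other direction, any $r$ given edges are all present with probability at most $\beta^r$, because deleting them from a forest leaves a forest. If $\Lambda$ contains the ball of radius $r$ about $v$, a union bound over paths gives $\PP_{\Lambda,\beta}(v\lr\partial)\leq(\Delta\beta)^r$. This tends to zero when $\beta<1/\Delta$. \qed

\begin{remark}
Given the other edges, an edge $e$ is present with probability at most $\beta c(e)/(1+\beta c(e))\leq1-e^{-\beta c(e)}$. The arboreal gas is thus dominated by independent bond percolation with the latter parameters. Since there are transient trees with $p_c=1$, uniformity cannot be dropped from \eqref{eq:UT}.

The domination also shows that Theorem~\ref{thm:main} contains the transient case of the gap for site percolation in \cite{Bas,HST}. Suppose that $\sum_{y\sim x}c(x,y)\leq1$ for all $x$, as holds for the conductances of \cite{Bas}. Sampling the two orientations of each edge independently does not change the law of the set reachable from $v$. Every reachable vertex other than $v$ has an open incoming edge, and the events of having such an edge are independent, with probability at most $1-e^{-\beta}$. Hence \eqref{eq:UT} implies $p_c^{\mathrm{site}}\leq1-e^{-5/\varepsilon}$.
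\end{remark}

\section{Proof of Theorem~\ref{thm:many}}\label{sec:many}

We work on $G_\Lambda$ with $W=\beta c$, and set $\psi=1$ outside $\Lambda$. In this section, $K$ denotes a finite constant that depends only on $\beta,\varepsilon,\bar c,\kappa$ and $d$, and may change from line to line. Define the symmetric kernel
\[
q_\Lambda(x,z):=\EE\big[g_\psi(x,z)^2\big]^{1/2}\qquad(x,z\in\Lambda).
\]
We will show that its rows are bounded in $\ell^2$, and that it controls connection probabilities.

Both steps use the fact that $\psi$ remains of order one after biasing by $g_\psi(x,z)^2$. The function $\Phi_0:=g_\psi(x,z)^2\det H$ is a monomial of order $7$. Since $R^*\leq1/100$, Proposition~\ref{prop:key} applies with $\lambda\leq1/3$ to all monomials of order at most $13$. Use the upper bound in \eqref{eq:moment} for $\Phi_0$, and the lower bound for $\Phi_0\psi_y^6$, $\Phi_0\psi_y^4$ and $\Phi_0\psi_y^2$ in turn. This gives, for every $y\in V$,
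\begin{equation}\label{eq:biased}
\EE\big[g_\psi(x,z)^2\psi_y^{-2}\big]\leq\tfrac32\,q_\Lambda(x,z)^2,\qquad
\EE\big[g_\psi(x,z)^2\psi_y^{6}\big]\leq8\,q_\Lambda(x,z)^2 .
\end{equation}

\begin{lemma}\label{lem:bubble}
For every finite $\Lambda$ and $x\in\Lambda$, we have $X:=\sum_{z\in\Lambda}q_\Lambda(x,z)^2\leq K$.
\end{lemma}

\begin{proof}
We use the classical truncation argument for Green functions. Let $u:=g_\psi(x,\cdot)$, extended by zero to $V$, so that $0\leq u\leq u(x)$. Put
\[
Y:=\sum_zu(z)^2\sum_{y\sim z}\frac{c(z,y)}{\psi_z\psi_y}.
\]
By \eqref{eq:biased}, $\EE[Y]\leq\frac32\bar cX$.

For $r>0$, let $N(r):=|\{u>r\}|$ and $u_r:=\min\{(u-r)^+,r\}$. The coarea formula and \eqref{eq:iso} give
\[
\sum_ec(e)|\nabla u_r(e)|=\int_r^{2r}|\partial^E\{u>\ell\}|_c\,d\ell\geq\kappa r\,N(2r)^{(d-1)/d}.
\]
Since $(\nabla u_r)^2\leq\nabla u_r\nabla u$ and $u$ is a Green function with pole at $x$,
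\[
\sum_{e=\{y,z\}}\beta c(e)\psi_y\psi_z\,\nabla u_r(e)^2\leq u_r(x)\leq r .
\]
Every edge with $\nabla u_r\neq0$ has an endpoint at which $u>r$. So the sum of $c(y,z)/(\psi_y\psi_z)$ over these edges is at most $Y/r^2$. By the Cauchy--Schwarz inequality,
\[
\kappa^2r^2N(2r)^{(2d-2)/d}\leq\frac r\beta\cdot\frac Y{r^2}.
\]
Thus $N(r)\leq K(Y/r^3)^\vartheta$, where $\vartheta:=d/(2d-2)$. The assumption $d>4$ says exactly that $3\vartheta<2$. Therefore
\[
\sum_zu(z)^2=\int_0^{u(x)}2rN(r)\,dr\leq KY^\vartheta u(x)^{2-3\vartheta}.
\]
We have $(2-3\vartheta)/(1-\vartheta)=(d-4)/(d-2)\in(0,1)$, and $\EE[u(x)]\leq K$ by \eqref{eq:k1}. H\"older's and Jensen's inequalities now give $X\leq K\,\EE[Y]^\vartheta\leq KX^\vartheta$. As $X$ is finite and $\vartheta<1$, the lemma follows.
\end{proof}

The next bound is an analogue of the tree-graph inequality of Aizenman and Newman \cite{AN}.

\begin{lemma}\label{lem:treegraph}
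For $B\subset\Lambda$ and $x,y\in B$,
\[
\PP_{\Lambda,\beta}(x\lr y\text{ by a path in }B)\leq q_\Lambda(x,y)+K\sum_{z\in B}q_\Lambda(x,z)\,q_\Lambda(y,z).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rep} and \eqref{eq:remove}, the case $x\nlr\partial$ contributes at most $\EE[g_\psi(x,y)]\leq q_\Lambda(x,y)$.

Otherwise, there is a vertex $z\in B$ such that the forest contains paths $\omega_1:z\to x$, $\omega_2:z\to y$ and $\omega_3:z\to\partial$, any two of which meet only at $z$. By \eqref{eq:tree} and Lemma~\ref{lem:rep}, a given triple is present with probability
\[
\frac1Z\,\nu\big[W_{\omega_1}W_{\omega_2}W_{\omega_3}D_{\omega_1\cup\omega_2\cup\omega_3}\big].
\]
Let $S\ni z$, and consider paths from $z$ that meet $S$ only at $z$. Decomposing on the first step, and using \eqref{eq:cramer}, $\Gamma^S\leq\Gamma$ and \eqref{eq:bpsi}, we find
\[
\sum_{\omega_3}W_{\omega_3}D_{S\cup\omega_3}\leq D_S\Big(\eta_z+\sum_{z'\in\Lambda}W_{zz'}\psi_{z'}\Big)=D_S\,b_z\psi_z .
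\]
In the same way, for $y\neq z$,
\[
\sum_{\omega_2}W_{\omega_2}D_{S\cup\omega_2}\leq D_S\sum_{z'\in\Lambda}W_{zz'}\Gamma_{z'y}=D_S\,b_z\Gamma_{zy}.
\]
The final bound remains valid for $y=z$, since then the left side is $D_S$ and $b_z\Gamma_{zz}\geq1$.

Summing over $\omega_3$, then $\omega_2$, then $\omega_1$, we see that the vertex $z$ contributes at most $\EE[b_z^2\psi_z\Gamma_{xz}\Gamma_{yz}]$. By \eqref{eq:bpsi} and \eqref{eq:ground},
\[
b_z^2\psi_z\Gamma_{xz}^2=\Big(\sum_{z'\sim z}\beta c(z,z')\psi_{z'}\Big)^2\psi_z\psi_x^2\,g_\psi(x,z)^2 .
\]
Each term on the right contains five factors of $\psi$ besides $g_\psi(x,z)^2$. So \eqref{eq:biased} and H\"older's inequality bound the expectation by $8\beta^2\bar c^{\,2}q_\Lambda(x,z)^2$. The same holds with $y$ in place of $x$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

Now let $\PP$ be a wired limit. After passing to a subsequence of the exhaustion, $q_\Lambda$ converges pointwise to a symmetric kernel $q$ on $V$. By Lemma~\ref{lem:bubble}, $\sum_zq(x,z)^2\leq K$ for all $x$. Letting $\Lambda\uparrow V$ and then $B\uparrow V$ in Lemma~\ref{lem:treegraph}, we obtain
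\[
\PP(x\lr y)\leq q(x,y)+K\sum_zq(x,z)\,q(y,z).
\]
For each fixed $z$, we have $q(y,z)=q(z,y)\to0$ as $y\to\infty$. Being bounded in $\ell^2(V)$, the vectors $q(y,\cdot)$ therefore tend weakly to zero. It follows that $\PP(x\lr y)\to0$ as $y\to\infty$, for each fixed $x$.

Given $m,j\geq1$ and $\delta>0$, choose $mj$ vertices whose pairwise connection probabilities are at most $\delta$, and divide them into $m$ groups of size $j$. If no two of the vertices are connected and each group meets an infinite tree, then there are at least $m$ infinite trees. Hence, by \eqref{eq:finite},
\[
\PP(\text{there are fewer than $m$ infinite trees})\leq(mj)^2\delta+m(1-\sqrt\alpha)^j .
\]
Letting $\delta\to0$ and then $j\to\infty$ shows that this probability is zero for every $m$. \qed

\section{Proof of Theorem~\ref{thm:reinforced}}\label{sec:reinforced}

Let $o$ be the starting vertex, let $\Lambda\ni o$ be finite, and let $\overline W$ denote the weights $\beta c$ on $G_\Lambda$. Until it leaves $\Lambda$, each process behaves as it does on $G_\Lambda$.

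For the VRJP, set $W=\overline W$. For the ERRW, let the $W_e$ be independent $\mathrm{Gamma}(a_e,1)$ variables, where $a_e\geq1+\overline W_e$ is the initial weight of $e$ after parallel edges have been merged. In both cases, let $\mathbf E$ denote expectation over $W$ and over $b$ sampled from $\nu_W$. We claim that
\begin{equation}\label{eq:resbound}
\mathbf E[g_\psi(o,o)]\leq\frac1{\varepsilon\beta-3}.
\end{equation}
For the VRJP, this is \eqref{eq:green} with $\Phi=1$.

For the ERRW, fix $\delta>0$ and let $\mathbf E_\delta$ be $\mathbf E$ conditioned on the event that $W_e\geq\delta$ for all $e$. By \eqref{eq:tdensity}, the joint density of $(W,t)$ is then proportional to
\[
\sqrt{\tau(W,t)}\,e^{-\sum_xt_x}\prod_{e=\{x,z\}}W_e^{a_e-1}e^{-W_e\cosh(t_x-t_z)}\mathbf 1_{\{W_e\geq\delta\}} .
\]
It decays exponentially in $W$ and doubly exponentially in $t$, so $M:=\max_x\mathbf E_\delta[\psi_x^{-2}]$ is finite.

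Given $t$ and the other weights, the density of $W_e$ is a non-decreasing function times the Gamma density with shape $a_e$ and rate $\cosh(t_x-t_z)$. The conditional mean of $1/W_e$ is therefore at most $\cosh(t_x-t_z)/(a_e-1)$. Since $\cosh(t_x-t_z)/(\psi_x\psi_z)=\frac12(\psi_x^{-2}+\psi_z^{-2})$, we obtain
\[
\mathbf E_\delta\Big[\frac1{W_e\psi_x\psi_z}\Big]\leq\frac M{\overline W_e}.
\]
Using the minimising flow for $\overline W$ as a test flow, as in \eqref{eq:thomson}, gives $\mathbf E_\delta[g_\psi(y,y)]\leq M/(\varepsilon\beta)$ for all $y\in\Lambda$. Identity \eqref{eq:ward} with $\Phi=1$ holds for each $W$, and averaging it gives $M\leq1+3M/(\varepsilon\beta)$. This proves \eqref{eq:resbound} for $\mathbf E_\delta$. Letting $\delta\to0$ proves it for $\mathbf E$, by monotone convergence.

Replacing $t$ by $t-t_o$ multiplies the expression \eqref{eq:tdensity} by $e^{t_o}=\psi_o$, and rescales all conductances by a common factor. By Theorem~\ref{thm:ST}, the process started at $o$ is thus the random walk with conductances $W_{xy}\psi_x\psi_y$, in an environment with law $\mathbf E[\psi_o\,\cdot\,]$.

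Let $N_\Lambda$ be the number of visits to $o$ before the walk hits $\partial$. Given the environment, the mean of $N_\Lambda$ is the total conductance at $o$ times the resistance to $\partial$. By \eqref{eq:bpsi} and \eqref{eq:ground}, this equals $b_o\psi_o^2\,g_\psi(o,o)=b_o\Gamma_{oo}$. By Jensen's inequality and the Cauchy--Schwarz inequality, the mean of $\sqrt{N_\Lambda}$ is at most
\[
\mathbf E\big[\psi_o\sqrt{b_o\Gamma_{oo}}\big]\leq\mathbf E[\psi_ob_o]^{1/2}\,\mathbf E[\psi_o\Gamma_{oo}]^{1/2}.
\]
Lemma~\ref{lem:onesite} and \eqref{eq:aty} give $\nu[\psi_y]=1$ for all $y$, and $\nu[\psi_o\Gamma_{oo}]=\nu[g_\psi(o,o)]$. By \eqref{eq:bpsi}, the first expectation on the right is $\sum_y\mathbf E[W_{oy}]$, which is finite and does not depend on $\Lambda$. The second is bounded by \eqref{eq:resbound}. Letting $\Lambda\uparrow V$, we conclude that the square root of the total number of visits to $o$ has finite mean. That number is therefore almost surely finite. \qed

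\begin{thebibliography}{CJSSS04}

\bibitem[AN84]{AN} M. Aizenman and C. M. Newman. \emph{Tree graph inequalities and critical behavior in percolation models}. J. Stat. Phys. 36 (1984).

\bibitem[ACK14]{ACK} O. Angel, N. Crawford and G. Kozma. \emph{Localization for linearly edge reinforced random walks}. Duke Math. J. 163 (2014).

\bibitem[Bas26]{Bas} J. Bassil. \emph{Counting minimal vertex cutsets and a gap at 1 for site percolation on vertex-transitive graphs}. arXiv:2610.08261.

\bibitem[BCH24]{BCH} R. Bauerschmidt, N. Crawford and T. Helmuth. \emph{Percolation transition for random forests in $d\geq3$}. Invent. Math. 237 (2024).

\bibitem[BCHS21]{BCHS} R. Bauerschmidt, N. Crawford, T. Helmuth and A. Swan. \emph{Random spanning forests and hyperbolic symmetry}. Comm. Math. Phys. 381 (2021).

\bibitem[CJSSS04]{CJSSS} S. Caracciolo, J. L. Jacobsen, H. Saleur, A. D. Sokal and A. Sportiello. \emph{Fermionic field theory for trees and forests}. Phys. Rev. Lett. 93 (2004).

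\bibitem[DST15]{DST} M. Disertori, C. Sabot and P. Tarr\`es. \emph{Transience of edge-reinforced random walk}. Comm. Math. Phys. 339 (2015).

\bibitem[DSZ10]{DSZ} M. Disertori, T. Spencer and M. R. Zirnbauer. \emph{Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model}. Comm. Math. Phys. 300 (2010).

\bibitem[Eas22]{Eas} P. Easo. \emph{The wired arboreal gas on regular trees}. Electron. Commun. Probab. 27 (2022).

\bibitem[EST25]{EST} P. Easo, F. Severo and V. Tassion. \emph{Counting minimal cutsets and $p_c<1$}. Forum Math. Pi (2025).

\bibitem[HH24]{HH} N. Halberstam and T. Hutchcroft. \emph{Uniqueness of the infinite tree in low-dimensional random forests}. Probab. Math. Phys. 5 (2024).

\bibitem[HST26]{HST} I. Hartarsky, F. Severo and A. Teixeira. \emph{Weighted isoperimetry implies percolation}. arXiv:2609.07768.

\bibitem[LW20]{LW} G. Letac and J. Weso{\l}owski. \emph{Multivariate reciprocal inverse Gaussian distributions from the Sabot--Tarr\`es--Zeng integral}. J. Multivariate Anal. 175 (2020).

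\bibitem[{\L}P92]{LuP} T. {\L}uczak and B. Pittel. \emph{Components of random forests}. Combin. Probab. Comput. 1 (1992).

\bibitem[LP16]{LP} R. Lyons and Y. Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem[PS23]{PS} C. Panagiotis and F. Severo. \emph{Gap at 1 for the percolation threshold of Cayley graphs}. Ann. Inst. Henri Poincar\'e Probab. Stat. 59 (2023).

\bibitem[Pou24]{Pou} R. Poudevigne-Auboiron. \emph{Monotonicity and phase transition for the VRJP and the ERRW}. J. Eur. Math. Soc. 26 (2024).

\bibitem[RX22]{RX} G. Ray and B. Xiao. \emph{Forests on wired regular trees}. ALEA Lat. Am. J. Probab. Math. Stat. 19 (2022).

\bibitem[ST15]{ST} C. Sabot and P. Tarr\`es. \emph{Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model}. J. Eur. Math. Soc. 17 (2015).

\bibitem[STZ17]{STZ} C. Sabot, P. Tarr\`es and X. Zeng. \emph{The vertex reinforced jump process and a random Schr\"odinger operator on finite graphs}. Ann. Probab. 45 (2017).

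\bibitem[SZ19]{SZ} C. Sabot and X. Zeng. \emph{A random Schr\"odinger operator associated with the vertex reinforced jump process on infinite graphs}. J. Amer. Math. Soc. 32 (2019).

\bibitem[TT20]{TT} R. Tessera and M. Tointon. \emph{Sharp relations between volume growth, isoperimetry and escape probability in vertex-transitive graphs}. arXiv:2001.01467.

\bibitem[Woe00]{Woe} W. Woess. \emph{Random Walks on Infinite Graphs and Groups}. Cambridge University Press, 2000.

\end{thebibliography}

\end{document}
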